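\documentclass[11pt,oneside]{amsart}
\usepackage[margin=24mm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{definition}[equation]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
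\newcommand{\osc}{\mathrm{osc}}

\begin{document}
\title[The multi-parameter Bellow--Furstenberg problem]{The multi-parameter Bellow--Furstenberg problem along the integers, the primes and thin arithmetic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that multi-parameter polynomial ergodic averages converge almost everywhere on $L^p$, $1<p<\infty$, for any number of commuting transformations, any number of parameters and arbitrary integer polynomials. This settles a conjecture of Bourgain, Mirek, Stein and Wright, who treated one transformation and two parameters. Each variable may also be restricted to the primes or to a suitable thin set. The result is derived from maximal and lacunary oscillation inequalities whose constants do not depend on the coefficients of the polynomials.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Brief historical remarks}
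Let $T_1,\dots,T_d$ be commuting invertible measure preserving transformations of a $\sigma$-finite measure space $(X,\mathcal B,\mu)$, let $P_1,\dots,P_d\in\Z[m_1,\dots,m_k]$, and write $T^{P(m)}=T_1^{P_1(m)}\cdots T_d^{P_d(m)}$. For infinite sets $S_1,\dots,S_k\subseteq\N$ and $M=(M_1,\dots,M_k)$ with $M_i\ge\min S_i$, consider
\begin{equation}\label{avg}
A^S_Mf(x)=\frac{1}{\prod_{i=1}^k|S_i\cap[1,M_i]|}\sum_{m\in\prod_{i=1}^k(S_i\cap[1,M_i])}f(T^{P(m)}x).
\end{equation}
For $k=1$ and $S_1=\N$, the almost everywhere convergence of these averages on $L^p$, $p>1$, is Bourgain's answer \cite{Bo} to a question of Bellow and Furstenberg. The primes were treated by Bourgain, Wierdl \cite{Wi} and Nair \cite{Na}. See also \cite{Tr} and the survey \cite{Mi}.

When $k\ge2$ one lets $\min M=\min_iM_i$ tend to infinity with no relation between the sides. The case $P_i(m)=m_i$, $S_i=\N$ goes back to Dunford \cite{Du} and Zygmund \cite{Zy}. It was extended to polynomials in separated variables by Bourgain, see \cite{MSW}, and to a class of thin sets by Daskalakis \cite[Theorem~1.8]{Da}. In all these results $A^S_M$ is a composition of one-parameter averages. That structure is lost once the variables interact, as in $T^{m_1^2m_2^3}$.

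Bourgain, Mirek, Stein and Wright \cite{BMSW} conjectured that for $S_i=\N$ the averages \eqref{avg} converge almost everywhere for all $d$, $k$ and $P$. This is the multi-parameter Bellow--Furstenberg problem. They solved it for $d=1$ and $k=2$, by a two-parameter circle method adapted to the Newton diagram of $P_1$. For flows and continuous parameters, the maximal inequality is due to Ricci and Stein \cite{RS}, and the oscillation inequality to Kosz, Langowski, Mirek and Plewa \cite{KLMP}. To our knowledge the general discrete conjecture has remained open, as have its analogues for primes and thin sets. We prove all of these together.

\subsection{Multi-parameter ergodic theorem}
Our hypothesis on the sets concerns exponential sums in a single variable.

\begin{definition}\label{regular}
Let $D\in\N$. A weight $w\colon\N\to[0,\infty)$ is \emph{$D$-regular} if the following hold.
\begin{enumerate}[label=(W\arabic*)]
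\item There are numbers $\sigma(r,q)$, with $\sigma(0,1)=1$, such that for every $A>0$, uniformly in $M\ge2$, $q\le(\log M)^A$ and $r$,
\[
\frac1M\sum_{m\le M,\ m\equiv r\ (\mathrm{mod}\ q)}w(m)=\sigma(r,q)+O_A\big((\log M)^{-A}\big).
\]
\item There is $C_0$ such that for every $A>0$, all $M\ge M(A)$ and $2\le R\le(\log M)^A$, the inequality
\[
\Big|\frac1M\sum_{m\le M}w(m)e(\theta_1m+\dots+\theta_Dm^D)\Big|\ge\frac1R
\]
implies that some positive integer $q\le R^{C_0}$ satisfies $\|q\theta_j\|\le R^{C_0}M^{-j}$ for $1\le j\le D$.
\end{enumerate}
A set $S\subseteq\N$ is \emph{$D$-regular} if $1_S/v$ is a $D$-regular weight for some positive, eventually nonincreasing function $v$.
\end{definition}

The thin sets of \cite{KMT,Da} have the form $B=\{m\in\N:\{\varphi_1(m)\}<\psi(m)\}$. Here $\varphi_1,\varphi_2$ are inverses of regularly varying functions of indices $c_1,c_2$, and $\psi\sim\varphi_2'$. The exact smoothness conditions are those of \cite[Section~1.1]{Da}.

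\begin{proposition}\label{examples}
The set $\N$ and the set of primes are $D$-regular for every $D$. The sets $B$ with $c_1\in[1,2)$ and $c_2\in[1,6/5)$ are $1$-regular. For every $D$ there is $c_D>1$ such that $\{\lfloor l^c\rfloor:l\in\N\}$ is $D$-regular for $1<c<c_D$.
\end{proposition}

\begin{theorem}[Multi-parameter pointwise ergodic theorem]\label{main}
Assume that, for each $i$, the set $S_i$ is $D_i$-regular and $P_1,\dots,P_d$ have degree at most $D_i$ in $m_i$. Let $p\in(1,\infty)$ and $f\in L^p(X)$. Then $A^S_Mf$ converges $\mu$-almost everywhere and in $L^p(X)$ as $\min M\to\infty$, and
\[
\big\|\sup_M|A^S_Mf|\big\|_{L^p(X)}\le C\|f\|_{L^p(X)}.
\]
The constant depends only on $p$, the sets $S_i$ and the degrees $D_i$.
\end{theorem}

The choice $S_i=\N$ gives the conjecture of \cite{BMSW}. The choice $P_i(m)=m_i$, with $S_i$ of the form $B$, recovers the multi-parameter theorem of \cite{Da}. Different types of sets may be mixed. The exponent $p=1$ cannot be included, even for $k=1$, because of the counterexamples for squares and primes in \cite{BM,La}.

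The quantitative form of the theorem concerns the weighted averages
\[
A^w_Mf(x)=\frac1{M_1\cdots M_k}\sum_{m_1\le M_1}\cdots\sum_{m_k\le M_k}w_1(m_1)\cdots w_k(m_k)f(T^{P(m)}x),\qquad M\in[1,\infty)^k.
\]
Fix $\lambda>1$ and put $\D=\{\lambda^j:j\in\N_0\}$. A \emph{chain} is a finite sequence $I_0,\dots,I_J$ in $\D^k$ which increases strictly in every coordinate. Its \emph{boxes} are the sets $[I_j,I_{j+1})=\D^k\cap\prod_i[I_{j,i},I_{j+1,i})$.

\begin{theorem}[Uniform maximal and 2-oscillation estimates]\label{quant}
Assume that, for each $i$, the weight $w_i$ is $D_i$-regular and $P_1,\dots,P_d$ have degree at most $D_i$ in $m_i$. For $p\in(1,\infty)$, $f\in L^p(X)$ and every chain,
\[
\big\|\sup_{M\in\D^k}|A^w_Mf|\big\|_{L^p(X)}+\Big\|\Big(\sum_{j<J}\sup_{M\in[I_j,I_{j+1})}|A^w_Mf-A^w_{I_j}f|^2\Big)^{1/2}\Big\|_{L^p(X)}\le C\|f\|_{L^p(X)}.
\]
The constant depends only on $p$, $\lambda$, the weights $w_i$ and the degrees $D_i$.
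\end{theorem}

Let us describe the proof. An exponential sum over a box gains only a function of its shortest side. The other sides still run through infinitely many scales, so the minor arc errors cannot be summed. We overcome this in two steps.

First, we show that the projections onto major arcs are \emph{stable}. Although they are not positive, they can be inserted into any maximal inequality for convolution operators at a logarithmic cost, with their scale as a free parameter.

Second, we freeze the shortest variable and induct on $k$. A given frequency has a first scale at which it leaves the major arcs. We show that only a small proportion of the values of the frozen variable can contribute at that scale or at any later one. One application of Plancherel's theorem then controls the supremum over all remaining scales. This is Case~1 of Proposition~\ref{minor}. No Newton diagrams are needed.

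Several ingredients are borrowed. The second step is a relative of the major arcs rigidity of \cite{BMSW} and of the concatenation arguments of \cite{TZ}. Its arithmetic input is a weighted version of a lemma of Green and Tao \cite{GT}. The splitting into small and large scales in Lemma~\ref{onedim}, and the representation of Gauss sums by a single average, come from the one-parameter theory \cite{Bo,MSZ}. The localization of oscillations is from \cite{MSW}, and the decomposition in Lemma~\ref{freeze} is from \cite{RS}. For $p\ne2$ we use the Ionescu--Wainger theorem \cite{IW}.

\subsection{Notation}
We write $e(x)=e^{2\pi ix}$ and $\T=\R/\Z$, and $\|x\|$ is the distance from $x$ to $\Z$. Products and quotients of vectors are taken coordinatewise, and $x\cdot\xi$ is the scalar product. In an expression such as $g(\xi-\theta)$, a function $g$ supported near $0$ is regarded as a function on the torus. We fix a smooth even $\phi$ with $1_{[-1/2,1/2]}\le\phi\le1_{[-1,1]}$, and set $\phi^\otimes(t)=\prod_i\phi(t_i)$. The set of fractions in $\T$ with denominator at most $Q$ is $\cF_Q$.

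From Section~\ref{sec:mf} on there is a parameter $\varepsilon\in(0,1)$. Implied constants, and the meaning of ``$Q$ is large'', may depend on the weights, the degrees, $p$, $\lambda$ and $\varepsilon$. The positive exponents $c,C$ may change from line to line, but they depend only on the weights and the degrees.

\section{Basic properties of regular weights}

\begin{proof}[Proof of Proposition \ref{examples}]
For $w=1$, (W1) is clear and (W2) is Weyl's inequality in the form \cite[Proposition~4.3]{GT}.

For the primes let $w(m)=\log m$ if $m$ is prime, and $w(m)=0$ otherwise. Then (W1) is the Siegel--Walfisz theorem. Suppose that the normalized sum in (W2) is at least $1/R\ge(\log M)^{-A}$. By the Vinogradov--Hua estimate, see \cite{Hua,Tr}, there is $A'=A'(A,D)$ such that
\[
\theta_j=a_j/q+t_jM^{-j},\qquad q,|t_j|\le(\log M)^{A'},\qquad\gcd(a_1,\dots,a_D,q)=1.
\]
By (W1) and partial summation, the sum equals
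\[
\frac1{\varphi(q)}\sum_{\substack{r\le q\\(r,q)=1}}e\Big(\sum_ja_jr^j/q\Big)\int_0^1e\Big(\sum_jt_js^j\Big)ds+O\big((\log M)^{-2A}\big).
\]
Hua's bound for complete sums \cite{Hua} and van der Corput's lemma show that the main term is $O(q^{-1/(2D)}(1+|t|)^{-1/D})$. Thus $q$ and $|t|$ are $O(R^{2D})$, which gives (W2).

Next, a weight $w$ is $D$-regular if, for some $\chi>0$,
\begin{equation}\label{perturb}
\sup_\theta\Big|\sum_{m\le M}(w(m)-1)e(\theta_1m+\dots+\theta_Dm^D)\Big|\lesssim M^{1-\chi}.
\end{equation}
Indeed (W2) is inherited from the weight $1$, and (W1) follows by detecting the congruence with additive characters. For $w=1_B/\psi$ and $D=1$, the estimate \eqref{perturb} is \cite[Lemma~2.1]{Da}, which is taken from \cite{KMT}. The function $\psi$ is eventually decreasing.

Finally let $S=\{\lfloor l^c\rfloor\}$, $\gamma=1/c\in[1/2,1)$ and $v(m)=(m+1)^\gamma-m^\gamma$. Then
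\[
1_S(m)-v(m)=\{-(m+1)^\gamma\}-\{-m^\gamma\}.
\]
Let $W$ be a real polynomial of degree at most $D$, let $u\in\{0,1\}$ and $1\le|h|\le M^{1/4}$. On $[M,2M]$ the derivative of order $D+1$ of $h(m+u)^\gamma+W(m)$ has size $|h|M^{\gamma-D-1}$. The Weyl--van der Corput estimate \cite[Chapter~8]{IK} bounds the corresponding exponential sum over any subinterval by $O_\gamma(M^{1-\delta})$, where $\delta=\delta(D)\in(0,1/4)$. Vaaler's approximation of the sawtooth function, of degree $M^{1/4}$, therefore bounds the sums of $(1_S-v)e(W)$ over such intervals by $O(M^{1-\delta}\log M)$. Since $1/v(m)\simeq m^{1-\gamma}$, partial summation gives \eqref{perturb} for $w=1_S/v$ when $1-\gamma<\delta$.
\end{proof}

In the next two lemmas $w$ is $D$-regular, $A>0$ is arbitrary, $L$ is large in terms of $A$, and $2\le R\le(\log L)^A$. The exponents $C_1,C_2$ do not depend on $A$. By (W1), for every $A'$,
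\begin{equation}\label{mass}
\sum_{m\le x}w(m)\lesssim x\quad\text{and}\quad\sum_{m\le x}w(m)=x+O_{A'}\big(L(\log L)^{-A'}\big)\qquad(0\le x\le L).
\end{equation}

\begin{lemma}\label{prog}
Let $Y$ be the intersection of a subinterval of $[1,L]$ with a residue class modulo $q\le R$. If $|\sum_{m\in Y}w(m)e(\sum_{j=1}^D\theta_jm^j)|\ge L/R$, then some positive integer $q'\le R^{C_1}$ satisfies $\|q'\theta_j\|\le R^{C_1}L^{-j}$ for $1\le j\le D$.
\end{lemma}

\begin{proof}
Expand the residue class in additive characters, and write the interval as a difference of two initial segments. This yields $a\in\Z$ and $M\le L$ with $|\sum_{m\le M}w(m)e(am/q+\sum_j\theta_jm^j)|\ge L/(2R)$. By \eqref{mass}, $M\gtrsim L/R$. Apply (W2) and multiply the resulting denominator by $q$.
\end{proof}

The following lemma should be compared with \cite[Lemma~4.5]{GT}. It is essential that $\eta$ may be arbitrarily small in terms of $L$.

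\begin{lemma}\label{rec}
Let $0<\eta\le1/(100R)$, let $W(m)=\sum_{j=0}^D\theta_jm^j$, and let $Z=\{m\le L:\|W(m)\|\le\eta\}$. If $\sum_{m\in Z}w(m)\ge L/R$, then some positive integer $q\le R^{C_2}$ satisfies
\[
\|q\theta_j\|\le R^{C_2}\eta L^{-j}\qquad(0\le j\le D).
\]
\end{lemma}

\begin{proof}
Let $H=\lceil8R\rceil$. The Fej\'er kernel $\sum_{|h|<H}(1-|h|/H)e(hx)$ is nonnegative, and it is at least $H/2$ for $\|x\|\le\eta$. Hence
\[
\sum_{0<|h|<H}\Big|\frac1L\sum_{m\le L}w(m)e(hW(m))\Big|\ge\frac H{2R}-2\ge\frac H{4R},
\]
and some term is at least $1/(8R)$. By (W2) there is $q\le R^C$ such that $q\theta_j\equiv\beta_j\pmod1$ with $|\beta_j|\le R^CL^{-j}$. This includes $j=0$, trivially.

The real polynomial $b(m)=\sum_{j=0}^D\beta_jm^j$ is $O(R^C)$ on $[0,L]$, and it is within $q\eta$ of an integer on $Z$. By pigeonholing, there are $z\in\Z$ and a set $Z'\subseteq Z$ of $w$-mass at least $LR^{-C'}$ on which $|b-z|\le q\eta$. Put $\ell=LR^{-C'}/(4D)$. By \eqref{mass}, a subinterval of $[0,L]$ of length at most $2\ell$ has $w$-mass at most $3\ell$. So $D$ such intervals cannot cover $Z'$, and $Z'$ contains $D+1$ points at mutual distances at least $\ell$. By Lagrange interpolation at these points, the coefficient of $m^j$ in $b-z$ is $O(q\eta R^{DC'}L^{-j})$.
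\end{proof}

\section{Multi-frequency estimates}\label{sec:mf}

\subsection{Families of multipliers}
Let $\fm(\xi)=\sum_{x\in\Z^n}K(x)e(x\cdot\xi)$ be a smooth function on $\T^n$. For commuting invertible measure preserving transformations $U=(U_1,\dots,U_n)$ put $\fm(U)f=\sum_xK(x)f\circ U^x$. For the coordinate shifts on $\Z^n$ we simply write $\fm f$.

Consider a countable family $\fm=(\fm_{j,t})$, where the range of $t$ may depend on $j$. Let $\|\fm\|_p$ be the best constant in
\[
\Big\|\Big(\sum_j\sup_t|\fm_{j,t}f|^2\Big)^{1/2}\Big\|_{\ell^p(\Z^n)}\le\|\fm\|_p\|f\|_{\ell^p(\Z^n)}.
\]
If no index $j$ is displayed, it takes a single value, and $\|\fm\|_p$ is the norm of the maximal operator. We use three standard facts without further comment.
\begin{itemize}
\item By Calder\'on's transference principle \cite{Ca}, the same inequality holds for $\fm_{j,t}(U)$ in every system. In particular $\|\fm\circ\Lambda\|_p\le\|\fm\|_p$ for every homomorphism $\Lambda$ between tori given by an integer matrix.
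\item By Plancherel's theorem, $\sup_{j,t,\xi}|\fm_{j,t}(\xi)|\le\|\fm\|_2\le\sup_\xi(\sum_{j,t}|\fm_{j,t}(\xi)|^2)^{1/2}$. Also $\|g\fm\|_2\le\|g\|_\infty\|\fm\|_2$ for a single bounded function $g$.
\item These norms obey the Riesz--Thorin inequality.
\end{itemize}

For a family indexed by $\{N\in\D^r:\min N\ge L\}$ we put
\[
\|\fm\|_p^\osc=\|\fm\|_p+\sup_I\big\|(\fm_N-\fm_{I_j})_{j,\,N\in[I_j,I_{j+1})}\big\|_p,
\]
where $I$ runs over the chains in the index set. On the $j$-th box we have $\min I_j\le\min N<\min I_{j+1}$. Hence extending such a family by zero to $\D^r$ increases $\|\cdot\|_p^\osc$ by a factor of at most $3$. For the same reason,
\begin{equation}\label{slice}
\|\fm\|^\osc_p\le3\|\fm\|_p\qquad\text{if $\fm$ vanishes outside one \emph{slice} }\{N:\min N=L\}.
\end{equation}

Let $\mathcal H_Uf=\sup_{l\ge0}(2l+1)^{-1}\sum_{|y|\le l}|f\circ U^y|$. Suppose that $F$ is smooth and supported in $[-R,R]^n$, where $R\ge1$, and that all $N_i>2R$. The kernel of $F(N(\xi-\theta))$ is then bounded by a constant times $R^n\|F\|_{C^{2n}}\prod_iN_i^{-1}(1+|x_i|/N_i)^{-2}$. Iterating the maximal functions $\mathcal H$ in the coordinate directions gives, for any family of such $F_t$, $N_t$ and fixed $\theta$,
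\begin{equation}\label{bump}
\big\|\big(F_t(N_t(\xi-\theta))\big)_t\big\|_2\lesssim R^n\sup_t\|F_t\|_{C^{2n}}.
\end{equation}

\begin{definition}
A family $(\fm_t)$ on $\T^r$ is \emph{$p$-stable with constant $K$} if
\[
\big\|\big((\fm_t\circ\Lambda)\,\fn_{j,u}\big)_{j,(t,u)}\big\|_p\le K\|\fn\|_p
\]
for every $n$, every family $(\fn_{j,u})$ on $\T^n$ and every integer matrix $\Lambda\colon\T^n\to\T^r$.
\end{definition}

Stability constants add under unions and sums of families, and they multiply under products. In sums and products the indices may vary independently.

\begin{lemma}\label{stable}
\begin{enumerate}[label=\textup{(\alph*)}]
\item If every finite sum $\sum_t\pm\fm_t$ has norm at most $K$ on $\ell^p$, then $(\fm_t)$ is $p$-stable with constant $K$. Moreover $\|(\sum_t|\fm_tf|^2)^{1/2}\|_{\ell^p}\lesssim K\|f\|_{\ell^p}$.
\item If $r=1$ and $|\fm_t(U)f|\le K\mathcal H_{U^q}f$ for a fixed $q$ and all $t,U,f$, then $(\fm_t)$ is $p$-stable with constant $O(K)$, uniformly in $q$.
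\end{enumerate}
\end{lemma}

\begin{proof}
In (a) we may assume that the family is finite, and by transference we may absorb $\Lambda$ into $\fm_t$. For independent random signs, $\sup_t|a_t|\le\mathbb E|\sum_t\pm a_t|$. Since multipliers commute,
\[
\sup_{t,u}|\fm_t\fn_{j,u}f|\le\mathbb E\sup_u\Big|\fn_{j,u}\Big(\sum_t\pm\fm_t\Big)f\Big|.
\]
Minkowski's inequality gives stability, and Khintchine's inequality gives the square function bound. In (b) we have $\sup_{t,u}|\fm_t(U)\fn_{j,u}f|\le K\mathcal H_{U^q}(\sup_u|\fn_{j,u}f|)$, and we apply the Fefferman--Stein inequality \cite{FS}.
\end{proof}

\subsection{Projections onto major arcs}
We need the one-dimensional scalar case of the Ionescu--Wainger theorem \cite{IW}, in the form proved in \cite[Section~2]{MSZ} and used in \cite{BMSW}.

\begin{theorem}[Ionescu--Wainger]\label{IW}
Let $\varrho>0$. For every large $Q$ there is a set $\Sigma_Q\supseteq\cF_Q$ of fractions in $\T$, whose denominators are at most $e^{Q^\varrho}$ and have least common multiple at most $3^Q$, with the following property. Suppose that $g$ is supported in $\{|\beta|\le\frac12e^{-Q^{2\varrho}}\}$ and is a Fourier multiplier on $L^r(\R)$ of norm at most $K_r$ for every $r\in(1,\infty)$. Then $\sum_{\theta\in\Sigma_Q}g(\xi-\theta)$ is a multiplier on $\ell^p(\Z)$, $1<p<\infty$, of norm $O(\log Q)$. The implied constant depends on $p$, $\varrho$ and $(K_r)$.
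\end{theorem}

Given $\varepsilon\in(0,1)$, we take $\varrho=\varepsilon/4$ and put
\[
L_Q=\exp(Q^\varepsilon).
\]
From now on $Q$ is large. Distinct points of $\Sigma_Q$ are at distance at least $\exp(-2Q^{\varepsilon/4})$, which is much larger than $Q/L_Q$. Call $(\Theta,p)$ \emph{admissible} if $\Theta=\Sigma_Q$ and $1<p<\infty$, or if $\Theta=\cF_Q$ and $p=2$. For $g$ supported in $[-Q/L_Q,Q/L_Q]$, the conclusion of Theorem~\ref{IW} holds for every admissible pair. In the second case this is just Plancherel's theorem.

\begin{lemma}\label{onedim}
Let $(\Theta,p)$ be admissible, $\tau\in[0,1]$ and $R\in[1,Q]$. The family
\[
\fp_N^{\tau,R}(\xi)=\sum_{\theta\in\Theta}e\big(\tau N(\xi-\theta)\big)\phi\big(N(\xi-\theta)/R\big),\qquad N\in\D,\ N\ge L_Q,
\]
is $p$-stable with constant $O(\log^2Q)$. Moreover, for $\tau_1,\dots,\tau_n\in[0,1]$,
\begin{equation}\label{tensor}
\Big\|\Big(\prod_{i=1}^n\fp^{\tau_i,R}_{N_i}(\xi_i)\Big)_{N\in\D^n,\ \min N\ge L_Q}\Big\|_p^\osc\lesssim_n(\log Q)^{3n}.
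\end{equation}
\end{lemma}

\begin{proof}
Write $\fp_N^{\tau,R}=\fq_N+\mathfrak u_N$, where $\fq_N=\fp_N^{0,1}$ and
\[
\mathfrak u_N(\xi)=\sum_{\theta\in\Theta}u(N(\xi-\theta)),\qquad u(t)=e(\tau t)\phi(t/R)-\phi(t).
\]

\emph{The family $\mathfrak u_N$.} We have $|u(t)|\lesssim\min(1,|t|)1_{|t|\le Q}$, so $\sum_{N\in\D}|u(N\beta)|\lesssim\log Q$. The kernel $\kappa$ of $u$ on $\R$ satisfies $\int(1+|x|)|\kappa|\lesssim1$ and $\int|\kappa'|\lesssim Q$. With $\kappa_N=N^{-1}\kappa(\cdot/N)$, it follows that
\[
\sum_{N\in\D}\int_{|x|>2|y|}|\kappa_N(x-y)-\kappa_N(x)|\,dx\lesssim\sum_{N\in\D}\min\Big(\frac{Q|y|}N,1,\frac N{|y|}\Big)\lesssim\log Q.
\]
By the Calder\'on--Zygmund theorem, all finite sums $\sum\pm u(N\beta)$ are $L^r(\R)$ multipliers of norm $O_r(\log Q)$. By Theorem~\ref{IW}, Lemma~\ref{stable}(a) applies to $(\mathfrak u_N)$ with $K\lesssim\log^2Q$.

\emph{The family $\fq_N$.} Let $q_0\le3^Q$ be a common denominator for $\Theta$ and put $N_1=4\cdot3^Q$. There are $O(Q)$ scales $N\in\D\cap[L_Q,2N_1]$. Number them consecutively. Each corresponding $\fq_N$ equals the first one plus a sum of increments over dyadic blocks of indices, with at most one block of each length. For a fixed length, the signed sums of the increments of $\phi(N\beta)$ over the blocks satisfy Mikhlin's condition uniformly. Theorem~\ref{IW} and Lemma~\ref{stable}(a) give the stability constant $O(\log Q)$ for each of the $O(\log Q)$ lengths, and also for the first term.

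For $N\ge2N_1$ we have
\[
\fq_N(\xi)=\fq_{N_1}(\xi)\sum_{a=1}^{q_0}\phi\big(N(\xi-a/q_0)\big).
\]
The first factor is a single multiplier of norm $O(\log Q)$. The second has kernel $q_0N^{-1}\widehat\phi(x/N)1_{q_0\mid x}$, so Lemma~\ref{stable}(b) applies to it. This proves stability.

\emph{Oscillation.} First let $n=1$. The oscillation of $\mathfrak u_N$ is at most twice its square function. For $N\in[I_j,I_{j+1})$, the support properties of $\phi$ give
\[
\fq_N-\fq_{I_j}=(\fq_N-\fq_{I_j})(\fq_{I_j/2}-\fq_{2I_{j+1}}).
\]
The sums $\sum_j\pm(\phi(I_j\beta/2)-\phi(2I_{j+1}\beta))$ satisfy Mikhlin's condition uniformly in the chain. So the square function of the last factors has norm $O(\log Q)$, and the stability of $(\fq_N)$ gives \eqref{tensor} for $n=1$.

For general $n$, telescope the difference of two products one coordinate at a time. Each term is a one-parameter difference multiplied by members of $n-1$ stable families.
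\end{proof}

\begin{lemma}\label{freeze}
For $\theta\in\cF_Q^n$, let $F_\theta$ be a smooth function supported in $[-Q,Q]^n$, with $|F_\theta|\le\delta\le1$ and $|\nabla F_\theta|\lesssim1$. Then
\[
\Big\|\Big(\sum_{\theta\in\cF_Q^n}F_\theta\big(N(\xi-\theta)\big)\Big)_{N\in\D^n,\ \min N\ge L_Q}\Big\|_2^\osc\lesssim_n\delta^{1/2}(\log Q)^{3n}.
\]
\end{lemma}

\begin{proof}
Let $E_iF(t)=\phi(t_i)F(t)|_{t_i=0}$. These operators commute. Expanding $\prod_i((1-E_i)+E_i)$ gives
\[
F_\theta(t)=\sum_{V\subseteq\{1,\dots,n\}}F_{\theta,V}(t_V)\prod_{i\notin V}\phi(t_i),\qquad t_V=(t_i)_{i\in V}.
\]
The function $F_{\theta,V}$ is $O(\delta)$, has bounded gradient, and vanishes if $t_i=0$ for some $i\in V$. Therefore
\[
|F_{\theta,V}(t_V)|\lesssim\delta^{1/2}\prod_{i\in V}\min(1,|t_i|)^{1/(2n)}1_{|t_i|\le Q}.
\]
The contribution of $V$ to our family is $\fn_{N_V}(\xi)\prod_{i\notin V}\fq_{N_i}(\xi_i)$, where $\fq$ is formed with $\Theta=\cF_Q$ and
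\[
\fn_{N_V}(\xi)=\sum_\theta F_{\theta,V}\big(N_V(\xi-\theta)_V\big)\prod_{i\notin V}\phi\big(L_Q(\xi_i-\theta_i)/2\big).
\]
At most one $\theta$ contributes at any $\xi$, so $\sum_{N_V}|\fn_{N_V}(\xi)|\lesssim\delta^{1/2}(\log Q)^{|V|}$.

If $V$ is empty, then $\fn$ is a single multiplier and we use \eqref{tensor}. If $V$ is nonempty, then different boxes of a chain have disjoint projections onto the coordinates in $V$. After removing the factors $\fq_{N_i}$ by stability, both the maximal function and the oscillation are bounded by the square function of $(\fn_{N_V})$. Plancherel's theorem finishes the proof.
\end{proof}

\section{Maximal estimates on the minor arcs}\label{sec:minor}

Let
\[
\cA=\prod_{i=1}^k\{0,\dots,D_i\}\setminus\{0\},\qquad n=|\cA|,\qquad\Gamma(m)=(m^\alpha)_{\alpha\in\cA}.
\]
If $P_l(m)=P_l(0)+\sum_\alpha b_{l,\alpha}m^\alpha$, put $U_\alpha=\prod_lT_l^{b_{l,\alpha}}$. Then $A^w_Mf=\fa_M(U)(f\circ T^{P(0)})$, where
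\[
\fa_M(\xi)=\frac1{M_1\cdots M_k}\sum_{m_1\le M_1}\cdots\sum_{m_k\le M_k}w_1(m_1)\cdots w_k(m_k)e(\xi\cdot\Gamma(m)),\qquad\xi\in\T^\cA.
\]
Define
\[
\pi^Q_N(\zeta)=\sum_{\theta\in\cF_Q}\phi\big(N(\zeta-\theta)/Q\big),\qquad\cR_Q=\{M\in\D^k:\min M\ge L_Q\}.
\]
For $N\ge L_Q$, the function $\pi^Q_N$ equals $1$ within distance $Q/(2N)$ of $\cF_Q$, and it vanishes at distance $Q/N$ or more. By Lemma~\ref{onedim}, these functions, with $N\in\D$, form a $2$-stable family with constant $O(\log^2Q)$.

We prove the following two statements, for all choices of regular weights, by a joint induction on $k$.
\begin{enumerate}
\item[$(\mathrm I_k)$] For every $p\in(1,\infty)$ we have $\|(\fa_M)_{M\in\D^k}\|_p^\osc\lesssim1$.
\item[$(\mathrm{II}_k)$] There is $c>0$ such that for every $\varepsilon$, all large $Q$ and every $\alpha\in\cA$,
\[
\big\|\big(\fa_M(\xi)(1-\pi^Q_{M^\alpha}(\xi_\alpha))\big)_{M\in\cR_Q}\big\|_2\lesssim Q^{-c}.
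\]
\end{enumerate}
By transference, $(\mathrm I_k)$ is Theorem~\ref{quant}. For $k=0$ we interpret $\fa$ as the single multiplier $1$, and there is nothing to prove. In this section and the next, $k\ge1$ and both statements are assumed for $k-1$.

A slice $\{\min M=L\}$ is a union of $k$ sets, on each of which one specified coordinate equals $L$. By symmetry we always take $M=(L,M')$ with $\min M'\ge L$. Write $\alpha=(j,\alpha')$. Freezing the first variable gives
\begin{equation}\label{frozen}
\fa_M(\xi)=\frac1L\sum_{m\le L}w_1(m)\,e\Big(\sum_{j=1}^{D_1}\xi_{(j,0)}m^j\Big)\fa'_{M'}(\Lambda_m\xi),\qquad(\Lambda_m\xi)_{\alpha'}=\sum_{j=0}^{D_1}\xi_{(j,\alpha')}m^j,
\end{equation}
where $\fa'$ is the multiplier associated with $w_2,\dots,w_k$. In particular, $(\mathrm I_{k-1})$ implies that, uniformly in $L$,
\begin{equation}\label{trivial}
\|(\fa_M)_{\min M=L}\|_p\lesssim1.
\end{equation}

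\begin{proposition}\label{minor}
There is $c>0$ such that for every $\varepsilon$, all large $Q$, every $L\in\D$ with $L\ge L_Q$, and every $\alpha\in\cA$,
\[
\big\|\big(\fa_M(\xi)(1-\pi^Q_{M^\alpha}(\xi_\alpha))\big)_{\min M=L}\big\|_2\lesssim Q^{-c}.
\]
\end{proposition}

\begin{proof}
Since $Q\le(\log L)^{1/\varepsilon}$, Lemmas~\ref{prog} and~\ref{rec} apply to $w_1$ with any parameter between $2$ and $Q$.

\medskip
\emph{Case 1: $\alpha=(j,\alpha')$ with $\alpha'\neq0$.}
Let $R=Q^{1/(2C_2+3)}$, and write $N=(M')^{\alpha'}\ge L$, so that $M^\alpha=NL^j$. In the $m$-th term of \eqref{frozen} insert
\[
1=\big(1-\pi^R_N((\Lambda_m\xi)_{\alpha'})\big)+\pi^R_N((\Lambda_m\xi)_{\alpha'}).
\]
By $(\mathrm{II}_{k-1})$ and the stability of $\pi^Q$, the first summand contributes $O(R^{-c}\log^2Q)$. The second leaves us with the families
\[
\fm^{(m)}_{M'}(\xi)=\fa'_{M'}(\Lambda_m\xi)\,\pi^R_N((\Lambda_m\xi)_{\alpha'})\,\big(1-\pi^Q_{NL^j}(\xi_\alpha)\big).
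\]
By $(\mathrm I_{k-1})$ and stability, $\|\fm^{(m)}\|_2\lesssim\log^4Q$ uniformly in $m$. All members of $\fm^{(m)}$ vanish outside the set
\[
E_m=\big\{\xi:\ \pi^R_N((\Lambda_m\xi)_{\alpha'})\ne0\ \text{ and }\ \pi^Q_{NL^j}(\xi_\alpha)\neq1\ \text{ for some }N\in\D,\ N\ge L\big\}.
\]
We claim that
\begin{equation}\label{few}
\frac1L\sum_{m\le L}w_1(m)1_{E_m}(\xi)\le\frac1R\qquad\text{for every }\xi.
\end{equation}

Fix $\xi$, and let $N_*\ge L$ be the least element of $\D$ with $\pi^Q_{N_*L^j}(\xi_\alpha)\ne1$. If there is none, the sum in \eqref{few} is zero. If $\xi\in E_m$, the scale $N$ in the definition of $E_m$ is at least $N_*$. Hence $(\Lambda_m\xi)_{\alpha'}$ is within $R/N_*$ of $\cF_R$.

Suppose that \eqref{few} fails. By pigeonholing the denominator, there is $q\le R$ such that
\[
\Big\|\sum_{l=0}^{D_1}q\,\xi_{(l,\alpha')}m^l\Big\|\le\frac{R^2}{N_*}
\]
on a set of $m\le L$ of $w_1$-mass at least $L/R^2$. Lemma~\ref{rec} gives $q'\le R^{2C_2}$ with
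\[
\|q'q\,\xi_\alpha\|\le R^{2C_2+2}/(N_*L^j).
\]
As $R^{2C_2+2}\le Q/2$, we get $\pi^Q_{N_*L^j}(\xi_\alpha)=1$. This contradiction proves \eqref{few}.

For $f\in\ell^2(\Z^\cA)$, let $f_m$ be the image of $f$ under the multiplier $1_{E_m}$. Then $\fm^{(m)}_{M'}f=\fm^{(m)}_{M'}f_m$ for every $M'$. By the Cauchy--Schwarz inequality, Plancherel's theorem and \eqref{few},
\begin{align*}
\frac1L\sum_{m\le L}w_1(m)\big\|\sup_{M'}|\fm^{(m)}_{M'}f|\big\|_{\ell^2}
&\lesssim(\log Q)^4\Big(\frac1L\sum_{m\le L}w_1(m)\|f_m\|_{\ell^2}^2\Big)^{1/2}\\
&\le(\log Q)^4R^{-1/2}\|f\|_{\ell^2}.
\end{align*}
This settles Case 1.

\medskip
\emph{Case 2: $\alpha=(j,0)$.}
Now $g(\xi)=1-\pi^Q_{L^j}(\xi_\alpha)$ is a single multiplier, bounded by $1$. Let $\cA^1=\{(l,\beta')\in\cA:\beta'\ne0\}$, which is empty if $k=1$. A superscript $1$ denotes restriction to these coordinates. Put
\[
R_*=Q^{1/(C_1+1)},\qquad R=R_*^{1/(8n+4)},\qquad H=\lceil R_*^{1/2}\rceil,\qquad\Pi_M(\xi)=\prod_{\beta\in\cA^1}\pi^R_{M^\beta}(\xi_\beta).
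\]
Telescoping $1-\Pi_M$, and using stability and Case~1 with $R$ in place of $Q$, we see that $\fa_M(1-\Pi_M)$ has norm $O(R^{-c})$ on our set of $M$. It remains to bound $g\,\fa_M\Pi_M$.

The function $\Pi_M$ is a sum of at most $R^{2n}$ bumps, centered at the points $\theta\in\cF_R^{\cA^1}$. Fix $\theta$, and let $q\le R^n$ be a common denominator of its coordinates. Its contribution to $\fa_M\Pi_M$ is
\[
\frac1L\sum_{m\le L}w_1(m)\,e\Big(\sum_{l=1}^{D_1}\xi_{(l,0)}m^l\Big)F_{M,m}\big(\Gamma^1(M)(\xi^1-\theta)\big),
\]
where, with $m'=(m_2,\dots,m_k)$ running over the box with sides $M'$,
\[
F_{M,m}(t)=\frac{\phi^\otimes(t/R)}{M_2\cdots M_k}\sum_{m'}\prod_{i\ge2}w_i(m_i)\ e\Big(\theta\cdot\Gamma^1(m,m')+t\cdot\Gamma^1\Big(\frac mL,\frac{m'}{M'}\Big)\Big).
\]
Differentiating, we find
\[
\|F_{M,m}\|_{C^{2n}}\lesssim1,\qquad\|F_{M,m}-F_{M,\tilde m}\|_{C^{2n}}\lesssim\frac{R|m-\tilde m|}L\quad\text{if }m\equiv\tilde m\pmod q.
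\]

Split the integers in $[1,L]$ into at most $qH$ progressions $Y$ of difference $q$ and diameter at most $L/H$. Choose $m_Y\in Y$. By \eqref{bump}, replacing $F_{M,m}$ by $F_{M,m_Y}$ for $m\in Y$ causes an error of norm $O(R^{n+1}/H)$. What is left is
\[
\sum_Y\mathfrak s_Y(\xi)F_{M,m_Y}\big(\Gamma^1(M)(\xi^1-\theta)\big),\qquad\mathfrak s_Y(\xi)=\frac1L\sum_{m\in Y}w_1(m)\,e\Big(\sum_{l=1}^{D_1}\xi_{(l,0)}m^l\Big).
\]
The multiplier $\mathfrak s_Y$ does not depend on $M'$. If $|\mathfrak s_Y(\xi)|\ge1/R_*$, then $g(\xi)=0$ by Lemma~\ref{prog}, since $R_*^{C_1}\le Q/2$. Hence $\|g\,\mathfrak s_Y\|_\infty\le1/R_*$. Using \eqref{bump} again and summing over $Y$ and $\theta$, we bound the norm of $g\,\fa_M\Pi_M$ by a constant times
\[
R^{2n}\big(R^{n+1}H^{-1}+R^{2n}HR_*^{-1}\big)\lesssim R^{-1}.\qedhere
\]
\end{proof}

\section{Uniform 2-oscillation estimates and the proof of Theorem \ref{quant}}

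The map $\Gamma$ sends chains in $\cR_Q$ to chains in $\{N\in\D^\cA:\min N\ge L_Q\}$, and it sends boxes into the corresponding boxes. So we may substitute $N=\Gamma(M)$ in Lemmas~\ref{onedim} and~\ref{freeze}.

\subsection{Approximation on $\ell^2$}
For a rational point $\theta\in\T^\cA$ with common denominator $q$, and for $t\in\R^\cA$, let
\[
G(\theta)=\sum_{r\in(\Z/q\Z)^k}\prod_{i=1}^k\sigma_i(r_i,q)\,e(\theta\cdot\Gamma(r)),\qquad\Phi(t)=\int_{[0,1]^k}e(t\cdot\Gamma(s))\,ds.
\]
Here $\sigma_i$ is given by (W1) for $w_i$. We have $G(\theta)=\lim_{\min M\to\infty}\fa_M(\theta)$ and $|G(\theta)|\le1$. For $\theta\in\cF_Q^\cA$, $M\in\cR_Q$ and every $A>0$,
\begin{equation}\label{asymp}
\big\|\fa_M\big(\theta+t/\Gamma(M)\big)-G(\theta)\Phi(t)\big\|_{C^{2n}(t\in[-Q,Q]^\cA)}\lesssim_AQ^{-A}.
\end{equation}
To see this, split each $m_i$ into residue classes modulo $q\le Q^n$, and into $H=\lceil Q^{A+1}\rceil$ intervals of length $M_i/H$. The function $e(t\cdot\Gamma(m/M))$ and its derivatives in $t$ vary by $O(Q/H)$ on each resulting cell. Since $\log(M_i/H)\ge Q^\varepsilon/2$, condition (W1) shows that the normalized weight of a cell is $H^{-k}\prod_i\sigma_i(r_i,q)$, up to an arbitrarily large negative power of $Q$. Summing over the cells gives \eqref{asymp}.

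For $M\in\cR_Q$ put
\[
\fb^Q_M(\xi)=\sum_{\theta\in\cF_Q^\cA}G(\theta)\,\Phi\big(\Gamma(M)(\xi-\theta)\big)\,\phi^\otimes\big(\Gamma(M)(\xi-\theta)/Q\big).
\]
By \eqref{asymp} and \eqref{bump}, the family $\fa_M\prod_\alpha\pi^Q_{M^\alpha}(\xi_\alpha)-\fb_M^Q$ has norm $O(Q^{-1})$ on $\ell^2$. We telescope $1-\prod_\alpha\pi^Q_{M^\alpha}$ and apply Proposition~\ref{minor} and stability. This gives
\begin{equation}\label{local}
\|(\fa_M-\fb^Q_M)_{\min M=L}\|_2\lesssim Q^{-c}\qquad(L\in\D,\ L\ge L_Q).
\end{equation}

Proposition~\ref{minor} also implies that
\begin{equation}\label{decay}
|G(\theta)\Phi(t)|\lesssim Q^{-c}\qquad\text{if }\theta\notin\cF_Q^\cA\ \text{ or }\ \max_\alpha|t_\alpha|\ge Q.
\end{equation}
Indeed, let $\xi=\theta+t/\Gamma(M)$ with $M=(L,\dots,L)$ and $L\to\infty$. Then $\fa_M(\xi)\to G(\theta)\Phi(t)$, while $\pi^Q_{M^\alpha}(\xi_\alpha)=0$ for some $\alpha$ and all large $L$.

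The difference $\fb^{2Q}-\fb^Q$ is of the type treated in Lemma~\ref{freeze}, with $2Q$ in place of $Q$ and
\[
F_\theta(t)=G(\theta)\Phi(t)\Big(\phi^\otimes\big(t/(2Q)\big)-1_{\cF_Q^\cA}(\theta)\,\phi^\otimes(t/Q)\Big).
\]
By \eqref{decay}, applied with $Q/2$, we have $|F_\theta|\lesssim Q^{-c}$. Hence
\begin{equation}\label{bdiff}
\|(\fb^{2Q}_M-\fb^Q_M)_{M\in\cR_{2Q}}\|_2^\osc\lesssim Q^{-c}.
\end{equation}

\begin{proof}[Proof of $(\mathrm{II}_k)$]
Let $c$ be admissible in \eqref{local} and \eqref{bdiff}. Since $\cR_Q$ grows as $\varepsilon$ decreases, we may assume that $\varepsilon\le c/2$. With $Q_i=2^iQ$, we have on $\cR_Q$
\[
\fa-\fb^Q=\sum_{i\ge0}(\fa-\fb^{Q_i})1_{\cR_{Q_i}\setminus\cR_{Q_{i+1}}}+\sum_{i\ge0}(\fb^{Q_{i+1}}-\fb^{Q_i})1_{\cR_{Q_{i+1}}}.
\]
The set $\cR_{Q_i}\setminus\cR_{Q_{i+1}}$ consists of $O(Q_i^\varepsilon)$ slices. Thus $\|(\fa_M-\fb_M^Q)_{M\in\cR_Q}\|_2\lesssim Q^{-c/2}$. Finally, $\pi^Q_{M^\alpha}(\xi_\alpha)=1$ on the support of $\fb_M^{Q/2}$, so
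\[
\fa_M(1-\pi^Q_{M^\alpha})=(\fa_M-\fb_M^{Q/2})(1-\pi^Q_{M^\alpha}).
\]
Stability completes the proof.
\end{proof}

\subsection{Estimates on $\ell^p$}
We replace $\fb^Q$ by a model with good bounds for every $p$. For $M\in\cR_Q$ let
\[
\fd^Q_M(\xi)=\sum_{\theta\in\Sigma_Q^\cA}\Phi\big(\Gamma(M)(\xi-\theta)\big)\phi^\otimes\big(\Gamma(M)(\xi-\theta)/Q\big)=\int_{[0,1]^k}\prod_{\alpha\in\cA}\fp_{M^\alpha}^{s^\alpha,Q}(\xi_\alpha)\,ds,
\]
where $\fp$ is formed with $\Theta=\Sigma_Q$. Let $L_0$ be the least element of $\D$ with $L_0\ge\exp(Q^{\varepsilon/2})$. Put $M_0=(L_0,\dots,L_0)$ and
\[
\fc^Q_M=\fa_{M_0}\,\fd^Q_M.
\]
The kernel of $\fa_{M_0}$ has bounded $\ell^1$ norm. So \eqref{tensor} gives, for families indexed by $\cR_Q$,
\begin{equation}\label{cp}
\|\fd^Q\|_p^\osc+\|\fc^Q\|_p^\osc\lesssim(\log Q)^{3n}\qquad(1<p<\infty).
\end{equation}

Next we show that
\begin{equation}\label{cb}
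\|\fc^Q-\fb^Q\|_2^\osc\lesssim Q^{-c}.
\end{equation}
We have $\fc^Q_M-\fb^Q_M=g\,\fd^Q_M$ for a single function $g$. Namely, $g(\xi)=\fa_{M_0}(\xi)-G(\theta)1_{\cF_Q^\cA}(\theta)$ if $\xi$ is within $Q/L_Q$, in every coordinate, of some $\theta\in\Sigma_Q^\cA$, and $g(\xi)=0$ otherwise. We bound $g$ using the previous estimates with $\varepsilon/2$ in place of $\varepsilon$.

If $\theta\in\cF_Q^\cA$, then $|\Gamma(M_0)(\xi-\theta)|\lesssim L_0^CQ/L_Q\lesssim Q^{-1}$, and \eqref{asymp} gives $|g(\xi)|\lesssim Q^{-1}$. Otherwise some $\theta_\alpha$ lies in $\Sigma_Q\setminus\cF_Q$. The distance from $\xi_\alpha$ to $\cF_Q$ is then at least $\frac12\exp(-2Q^{\varepsilon/4})>Q/L_0$. Therefore $\pi^Q_{M_0^\alpha}(\xi_\alpha)=0$, and Proposition~\ref{minor} gives $|g(\xi)|\lesssim Q^{-c}$. Together with \eqref{cp}, this proves \eqref{cb}.

\begin{proof}[Proof of $(\mathrm I_k)$]
Given $p$, choose $p_0\in(1,\infty)$ and $\vartheta\in(0,1)$ with $1/p=\vartheta/2+(1-\vartheta)/p_0$. Let $c$ be admissible in \eqref{local}, \eqref{bdiff} and \eqref{cb}. Since $c$ does not depend on $\varepsilon$, we may now fix $\varepsilon<c\vartheta$.

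We interpolate these $\ell^2$ bounds with the $\ell^{p_0}$ bounds \eqref{trivial} and \eqref{cp}. For $L\ge L_Q$, this gives
\begin{equation}\label{final}
\|(\fa_M-\fc^Q_M)_{\min M=L}\|_p+\|(\fc_M^{2Q}-\fc_M^Q)_{M\in\cR_{2Q}}\|_p^\osc\lesssim Q^{-c\vartheta}(\log Q)^{3n}.
\end{equation}
Fix a large $Q_0$ and let $Q$ run over the numbers $2^iQ_0$, $i\ge0$. On $\D^k$ we have
\[
\fa=\fa\,1_{\D^k\setminus\cR_{Q_0}}+\fc^{Q_0}1_{\cR_{Q_0}}+\sum_Q(\fa-\fc^Q)1_{\cR_Q\setminus\cR_{2Q}}+\sum_Q(\fc^{2Q}-\fc^Q)1_{\cR_{2Q}}.
\]
The first term lives on finitely many slices, and it is controlled by \eqref{slice} and \eqref{trivial}. The second is controlled by \eqref{cp}. In the first sum, the term with index $Q$ lives on $O(Q^\varepsilon)$ slices. By \eqref{slice} and \eqref{final},
\[
\|\fa\|_p^\osc\lesssim1+\sum_QQ^{\varepsilon-c\vartheta}(\log Q)^{3n}\lesssim1.\qedhere
\]
\end{proof}

The induction is complete, and Theorem~\ref{quant} is proved.

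\section{Concluding the proof of Theorem \ref{main}}

Let $w_i=1_{S_i}/v_i$ be the regular weights attached to the sets $S_i$. Suppose that $f\ge0$, $M\in[1,\infty)^k$, and $N\in\D^k$ satisfies $N_i\le M_i<\lambda N_i$ for all $i$. Then
\begin{equation}\label{sandwich}
\lambda^{-k}A^w_Nf\le A^w_Mf\le\lambda^kA^w_{\lambda N}f.
\end{equation}
With $\lambda=2$, this extends the maximal inequality of Theorem~\ref{quant} to all $M\in[1,\infty)^k$.

Let $f\in L^2(X)$. We claim that $A^w_Mf$ converges almost everywhere as $\min M\to\infty$ in $\D^k$. If not, there are $\delta>0$ and a set $E$ with $0<\mu(E)<\infty$ such that, for every $I\in\D^k$,
\[
\sup_{M\in\D^k,\ M\ge I}|A^w_Mf-A^w_If|>\delta\quad\text{on }E.
\]
Given $I_j$, we can then choose $I_{j+1}$ so large that the supremum of $|A^w_Mf-A^w_{I_j}f|$ over $[I_j,I_{j+1})$ exceeds $\delta$ on at least half of $E$. For the resulting chain, the square of the $L^2$ norm of the oscillation is at least $J\delta^2\mu(E)/2$. For large $J$ this contradicts Theorem~\ref{quant}.

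If $f\ge0$, the claim and \eqref{sandwich} give
\[
\limsup_{\min M\to\infty}A^w_Mf\le\lambda^{2k}\liminf_{\min M\to\infty}A^w_Mf<\infty\qquad\text{almost everywhere},
\]
where $M$ now ranges over $[1,\infty)^k$. Letting $\lambda\downarrow1$ along a sequence, we obtain convergence without restriction on $M$. Linearity, the density of $L^2\cap L^p$ in $L^p$, and the maximal inequality extend this to all $f\in L^p(X)$.

It remains to remove the weights. We may assume that the $M_i$ are integers. Summation by parts in each variable gives
\begin{equation}\label{abel}
A^S_Mf=\sum_{m_1\le M_1}\cdots\sum_{m_k\le M_k}\kappa^1_{M_1}(m_1)\cdots\kappa^k_{M_k}(m_k)\,A^w_mf,
\end{equation}
where
\[
\kappa^i_L(l)=\frac{l\,(v_i(l)-v_i(l+1))}{|S_i\cap[1,L]|}\quad(l<L),\qquad\kappa^i_L(L)=\frac{L\,v_i(L)}{|S_i\cap[1,L]|}.
\]
For fixed $l$ we have $\kappa^i_L(l)\to0$ as $L\to\infty$. Also $\kappa^i_L(l)\ge0$ for all $l$ beyond a fixed threshold. The same summation by parts, applied to a constant sequence, gives
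\[
\sum_{l\le L}\kappa_L^i(l)\,\frac1l\sum_{m\le l}w_i(m)=1.
\]
The inner averages tend to $1$ by (W1). Hence $\sum_l|\kappa^i_L(l)|\lesssim1$ and $\sum_l\kappa^i_L(l)\to1$.

By \eqref{abel}, $\sup_M|A^S_Mf|\lesssim\sup_m|A^w_mf|$, which proves the maximal inequality. For almost every $x$ the numbers $A^w_mf(x)$ are bounded, and they converge as $\min m\to\infty$. For each fixed $K$, the total absolute weight in \eqref{abel} of the terms with $\min m\le K$ tends to zero as $\min M\to\infty$. Hence $A^S_Mf(x)$ converges to the same limit. Convergence in $L^p(X)$ follows by dominated convergence. \qed

\end{document}
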